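\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}

\begin{document}

\title[Long range operators]{Phase independence of the absolutely continuous spectrum for long range operators}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
By a theorem of Last-Simon, the absolutely continuous spectrum of an almost periodic Schr\"odinger operator on $\Z$ is the same for all phases. I determine how far this extends to hopping of infinite range. If the hopping has a finite first moment or, more generally, couples the two half lines by a trace class operator, then the multiplicity of the absolutely continuous spectrum is semicontinuous under right limits and thus constant on every minimal family. The first moment condition cannot be relaxed by any factor that tends to infinity: there is then a one-frequency quasi-periodic operator whose spectrum is purely absolutely continuous for one phase and purely singular for almost every phase.
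\end{abstract}
\maketitle

\section{Introduction}
A \textit{long range operator} is an operator $H=L_h+V$ on $\ell^2(\Z)$ of the form
\[
(Hu)(n)=\sum_{k\in\Z}h(k)u(n+k)+V(n)u(n).
\]
Here the \textit{hopping} $h\in\ell^1(\Z)$ satisfies $h(-k)=\overline{h(k)}$, and the potential $V$ is real and bounded. The examples to keep in mind are the quasi-periodic families
\begin{equation}
\label{qp}
H_\theta=L_h+v(\theta+n\alpha),\qquad \theta\in\T=\R/\Z,
\end{equation}
with $v$ continuous and $\alpha$ irrational. These come up even if one only cares about nearest neighbor hopping, because the Aubry dual of a quasi-periodic Schr\"odinger operator has infinite range unless the sampling function is a trigonometric polynomial.

In the Schr\"odinger case $h=\delta_1+\delta_{-1}$, the point spectrum and the singular continuous spectrum of $H_\theta$ can depend on $\theta$ \cite{JS}, but the absolutely continuous spectrum cannot. This was proved by Last-Simon \cite{LS} and Kotani \cite{Kot}. Last and Simon obtain it from a deterministic statement: the absolutely continuous spectrum of a half line operator is inherited by all its right limits. Stronger results for Jacobi matrices are due to Remling \cite{Rem11,Rem15}, and Oliveira-Carvalho \cite{OC} extend the constancy to a class of block Jacobi matrices.

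All these proofs work with transfer matrices or Weyl functions of finite size, which an operator of infinite range does not have. There has been much recent work on dynamical methods for hopping of finite range \cite{WXZ} and for exponentially decaying hopping \cite{GJY,LWYZ}. As far as I know, however, it has remained open whether the Last-Simon theorem holds for operators of infinite range, even if $h$ decays exponentially. We will see that it does under a mild decay condition, and that it fails just beyond this condition.

We need some notation. Let $(Su)(n)=u(n+1)$ and $H^{(n)}=S^nHS^{-n}$. A \textit{right limit} of $H$ is a strong limit of $H^{(n_j)}$ with $n_j\to\infty$; left limits are defined similarly. Let $P_+$ and $P_-$ be the projections onto $\ell^2(\Z_+)$ and $\ell^2(\Z_-)$, where $\Z_+=\{n\ge0\}$ and $\Z_-=\{n<0\}$, and let $H_\pm$ be the compressions of $H$ to these spaces. For a self-adjoint operator $T$, we denote by $\nu(x;T)$ the multiplicity function of its absolutely continuous part. This is defined for almost every $x\in\R$, and it determines that part up to unitary equivalence. We abbreviate $\nu_\pm(x;H)=\nu(x;H_\pm)$.

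\begin{Definition}
A bounded self-adjoint operator $H$ on $\ell^2(\Z)$ has \textit{trace class cuts} if $\{[H^{(n)},P_+]:n\in\Z\}$ is a relatively compact subset of the trace class.
\end{Definition}

In this case $H-H_-\oplus H_+$ is trace class, so $\nu=\nu_-+\nu_+$ by the Kato-Rosenblum theorem. If $H=L_h+V$, then the commutator depends neither on $n$ nor on $V$, and the condition just asks that the Hankel matrix $(h(i+j+1))_{i,j\ge0}$ be trace class. By Peller's theorem \cite[Chapter 6]{Pel}, this happens precisely if $\sum h(k)e^{ik\xi}$ lies in the Besov space $B^1_{1,1}$. The following elementary criteria are usually sufficient.

\begin{Proposition}
\label{Pex}
A bounded self-adjoint $H$ has trace class cuts in each of the following cases.\\
(a) The numbers $a_k=\sup_n|\langle\delta_n,H\delta_{n+k}\rangle|$ satisfy $\sum_{k\ge1}ka_k<\infty$, or $a_k=O(k^{-r})$ for some $r>3/2$.\\
(b) $H=L_h+V$, with $h(k)=|k|^{-r}$ for $k\ne0$ and some $r>1$.
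\end{Proposition}
\begin{proof}
It suffices to consider $P_-H^{(n)}P_+$. This matrix has $k$ entries at distance $k$ from the diagonal. The part with $2^j\le k<2^{j+1}$ has rank at most $2^{j+1}$, so comparison with the Hilbert-Schmidt norm bounds its trace norm by
\[
2^{j+1}\Bigl(\sum_{2^j\le k<2^{j+1}}a_k^2\Bigr)^{1/2}.
\]
In case (a), these bounds are summable in $j$. They do not depend on $n$, and each part lies in a fixed finite-dimensional space, so relative compactness follows. In case (b), the Hankel matrix
\[
(i+j+1)^{-r}=\frac1{\Gamma(r)}\int_0^\infty t^{r-1}e^{-(i+j+1)t}\,dt
\]
is positive semidefinite and has finite trace.
\end{proof}

Here is the first of our two main results.

\begin{Theorem}[Semicontinuity of the multiplicity]
\label{Tsemi}
Suppose that $H$ has trace class cuts, and let $K$ be a right limit of $H$. Then
\[
\nu_+(x;H)\le\min\{\nu_-(x;K),\nu_+(x;K)\}
\]
for almost every $x\in\R$. If $K$ is a left limit, then the same bound holds for $\nu_-(x;H)$.
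\end{Theorem}

Notice that $H$ need not be real, and no nondegeneracy of the hopping is assumed.

\begin{Corollary}
\label{Cmin}
Let $\tau$ be a minimal homeomorphism of a compact metric space $\Omega$. Let $\omega\mapsto H_\omega$ be a strongly continuous family of operators with trace class cuts, with $H_{\tau\omega}=SH_\omega S^{-1}$. Then there is an integer valued function $r(x)$ such that, for every $\omega\in\Omega$,
\[
\nu(x;H_\omega)=2r(x)\quad\text{for almost every }x\in\R.
\]
In particular, the absolutely continuous parts of all $H_\omega$ are unitarily equivalent.
\end{Corollary}
\begin{proof}
By minimality, each $H_{\omega'}$ is both a right and a left limit of each $H_\omega$. So Theorem \ref{Tsemi} bounds any of the functions $\nu_\pm(\cdot\,;H_\omega)$ by any other.
\end{proof}

This applies to \eqref{qp} as soon as $\sum|k||h(k)|<\infty$, with no conditions on $\alpha$ or on the regularity of the continuous function $v$, and equally well to several frequencies. Since the spectrum of $H_\theta$ as a set is independent of $\theta$ for all $h\in\ell^1$, one might suspect that the moment condition is an artifact of the proof. Our second main result says that it is not.

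\begin{Theorem}[Sharpness of the first moment condition]
\label{Tsharp}
Let $\varphi:\N\to[1,\infty)$ be any function with $\varphi(k)\to\infty$. Then there are a real, even $h\in\ell^1(\Z)$ with
\[
\sum_{k\ge1}\frac{k|h(k)|}{\varphi(k)}<\infty,
\]
a continuous $v:\T\to\R$ and an irrational $\alpha$ such that the operators \eqref{qp} have the following properties:\\
(1) $H_0$ has purely absolutely continuous spectrum;\\
(2) there is a set $Z\subset\R$ of Lebesgue measure zero that carries all spectral measures of $H_\theta$, for almost every $\theta$.
\end{Theorem}

So the density of states is singular, and yet one member of the family is purely absolutely continuous. If we take $\varphi(k)=\ln(e+k)$, then all moments of $h$ of order $s<1$ are finite. We conclude that \textit{the condition $\sum|k|^s|h(k)|<\infty$ guarantees phase independence of the absolutely continuous spectrum if and only if $s\ge1$.} The function $v$ is merely continuous, and I do not know whether smooth examples exist.

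Let me comment on the proofs. One way to prove a result like Theorem \ref{Tsemi} is to find a quantity that detects the absolutely continuous spectrum, is unchanged by shifts, and is semicontinuous under limits. This scheme is used in \cite{Rem15}, with the modulus of a reflection coefficient. Our quantity will be Voiculescu's quasicentral modulus \cite{V79}, which makes sense for any operator and also counts multiplicities.

The construction behind Theorem \ref{Tsharp} alternates between two small periodic perturbations. The first one changes the potential on most of a long period $p$, but not near the origin, and it makes the spectral measures look singular. The second one adds a hopping term of range $p$ and size $a/p$. It connects the untouched regions to each other, and this restores the original spectral measures near the origin, up to a small error in total variation. At the same time, it is too weak to undo the first step at a typical site. The constant $a$ will be independent of $p$, which is why we get arbitrarily close to a finite first moment.

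Section 2 contains the proof of Theorem \ref{Tsemi}. The two perturbations are analyzed in Section 3 and then combined in Section 4.

\section{Proof of Theorem \ref{Tsemi}}
We write $\|\cdot\|_1$ for the trace norm. For a bounded self-adjoint operator $T$ on a separable Hilbert space, put
\[
k_1(T)=\inf\,\liminf_{j\to\infty}\|[T,B_j]\|_1,
\]
where the infimum is over all sequences of finite rank operators $0\le B_1\le B_2\le\ldots$ that converge strongly to $1$. We will use Voiculescu's formula
\begin{equation}
\label{voic}
k_1(T)=\frac1\pi\int_\R\nu(x;T)\,dx;
\end{equation}
see \cite{V79}, or \cite[Sections 5, 7]{V18} for the statement in this form. We also need the following standard fact, which is checked by approximation with finite rank operators. If $X_j\to X$ and $Y_j\to Y$ strongly, these operators are self-adjoint, and $\|Z_j-Z\|_1\to0$, then
\begin{equation}
\label{xzy}
\|X_jZ_jY_j-XZY\|_1\to0.
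\end{equation}

\begin{Lemma}
\label{Lk}
Let $H$ be bounded and self-adjoint, with $[H,P_+]$ trace class. Suppose that $n_j\to\infty$, that $H^{(n_j)}\to K$ strongly, and that $[H^{(n_j)},P_+]\to[K,P_+]$ in trace norm. Then
\[
k_1(H_+)\le\min\{k_1(K_-),k_1(K_+)\}.
\]
\end{Lemma}
\begin{proof}
Let $0\le A\le1$ be an operator on $\ell^2(\Z)$ such that the matrix of $A-P_-$ is supported by $[-N,N]^2$ for some $N$. We first show that
\begin{equation}
\label{step}
k_1(H_+)\le\|[K,A]\|_1.
\end{equation}
We may assume that $n_1>N$ and $n_{j+1}-n_j>2N$. Then $A_j=S^{-n_j}AS^{n_j}$ has the form $1\oplus B_j$ on $\ell^2(\Z_-)\oplus\ell^2(\Z_+)$, with
\[
\mathbf 1_{[0,n_j-N)}\le B_j\le\mathbf 1_{[0,n_j+N]}.
\]
So the $B_j$ have finite rank and increase to $1$. With the trace class operator $\Gamma=H-H_-\oplus H_+$, we have that
\begin{equation}
\label{split}
[H,A_j]=0\oplus[H_+,B_j]+[\Gamma,A_j].
\end{equation}
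The last term tends to zero in trace norm by \eqref{xzy}, since $A_j\to1$ strongly. On the other hand,
\[
\|[H,A_j]\|_1=\|[H^{(n_j)},A]\|_1\to\|[K,A]\|_1.
\]
Indeed, the commutators with $P_-$ converge by assumption, and those with the finite rank operator $A-P_-$ converge by \eqref{xzy}. This proves \eqref{step}.

Now let $0\le B\le1$ be a finite rank operator on $\ell^2(\Z_\pm)$. Its compressions to $[-N,N]$ converge to $B$ in trace norm, so \eqref{step} also holds for $A=P_-\pm B$. Let $B$ run through a sequence that increases to the identity of $\ell^2(\Z_\pm)$. Then $A$ tends strongly to $1$ or to $0$, depending on the sign. Either way, we can split off the trace class operator $K-K_-\oplus K_+$ as in \eqref{split}, and we find that
\[
\|[K,A]\|_1=\|[K_\pm,B]\|_1+o(1).
\]
Thus $k_1(H_+)\le k_1(K_\pm)$.
\end{proof}

Now let $H$ and $K=\lim H^{(n_j)}$ be as in Theorem \ref{Tsemi}. We may assume that $n_j\to\infty$, since the reflection $n\mapsto-1-n$ will then take care of left limits. By relative compactness, the strong convergence $[H^{(n_j+n)},P_+]\to[K^{(n)},P_+]$ improves to convergence in trace norm, for each $n$. In particular, $K$ has trace class cuts, too.

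The functions $\nu_\pm$ of such an operator are integrable. Indeed, $[K_+,\mathbf 1_{[0,n)}]$ is a compression of $[K,\mathbf 1_{(-\infty,n)}]$, so its trace norm is bounded in $n$, and \eqref{voic} applies. The same argument works for $K_-$ and $H_\pm$.

It remains to localize Lemma \ref{Lk} in the energy. As noted in \cite[Section 7]{V18}, one can recover multiplicities from \eqref{voic} by applying it to functions of the operator. Let $f$ be a nonconstant real polynomial. From
\[
[H^l,P_+]=\sum_{i=0}^{l-1}H^i[H,P_+]H^{l-1-i}
\]
and \eqref{xzy}, we see that $f(H)$ and $f(K)$ satisfy the hypotheses of Lemma \ref{Lk}. Moreover, $f(H)-f(H_-\oplus H_+)$ is trace class, and hence so is $f(H)_+-f(H_+)$. By the Kato-Rosenblum theorem, these last two operators have the same multiplicity function. Finally, $\R$ splits into finitely many intervals on which $f$ is injective, and there both $f$ and its inverse preserve null sets. Thus
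\[
\nu(y;f(H_+))=\sum_{f(x)=y}\nu_+(x;H)
\]
almost everywhere, and \eqref{voic} gives
\[
\pi k_1(f(H)_+)=\int|f'(x)|\,\nu_+(x;H)\,dx.
\]
There are analogous formulae for $f(K)_\pm$. Take $f'=q^2$, with $q\ne0$ a real polynomial. Then Lemma \ref{Lk} says that
\[
\int q(x)^2\bigl(\nu_\pm(x;K)-\nu_+(x;H)\bigr)\,dx\ge0.
\]
The function in parentheses is integrable and compactly supported. By the Weierstrass theorem, we may therefore replace $q^2$ by any nonnegative continuous function, and it follows that $\nu_\pm(x;K)\ge\nu_+(x;H)$ almost everywhere. \hfill$\square$

\section{Perturbations of periodic operators}
Let $\mathcal P$ be the class of operators $H=L_h+V$ for which $V$ is periodic and $h$ is real, even and finitely supported, with \textit{range} $\rho=\max\{k:h(k)\ne0\}\ge1$. All potentials will be real.

Let me recall the basic Floquet theory; compare \cite[Section XIII.16]{RS}. If $p$ is a period of $V$ and $\zeta\in\C\setminus\{0\}$, then $H$ acts on the sequences with $u(n+p)=\zeta u(n)$. In the coordinates $u(0),\ldots,u(p-1)$, this action is given by a matrix $H(\zeta)$ whose entries are Laurent polynomials in $\zeta$ with real coefficients. The potential only contributes the diagonal matrix with entries $V(0),\ldots,V(p-1)$. For $|\zeta|=1$, these matrices are Hermitian, $H$ is their direct integral, and $\sigma(H)$ is the union of their spectra.

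The solution space of $Hu=Eu$ has dimension $2\rho$, and solutions with different multipliers $\zeta$ are linearly independent. Hence $\det(H(\zeta)-E)$ does not vanish identically in $\zeta$, for any $E$. In particular, none of the analytic eigenvalue branches is constant, so every $H\in\mathcal P$ has purely absolutely continuous spectrum.

\begin{Proposition}
\label{Pthin}
Let $H\in\mathcal P$ and $\epsilon>0$. Then there is a periodic potential $W$ with $\|W\|_\infty<\epsilon$ and $|\sigma(H+W)|<\epsilon$.
\end{Proposition}

For Schr\"odinger operators, this is due to Avila \cite{Av}, and we use his idea of concatenating potentials whose gaps cover all energies. What requires a new argument is the opening of these gaps, because many bands may now overlap at a given energy.

\begin{Lemma}
\label{Lgap}
Let $H\in\mathcal P$, $E\in\R$ and $\epsilon>0$. Then there is a periodic potential $W$ with $\|W\|_\infty<\epsilon$ and $E\notin\sigma(H+W)$.
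\end{Lemma}

We postpone the proof and first deduce the Proposition.

\begin{proof}[Proof of Proposition \ref{Pthin}]
By the Lemma and compactness, there are periodic potentials $W_1,\ldots,W_N$ with $\|W_i\|_\infty<\epsilon$ and a $\gamma>0$ such that each $E$ with $|E|\le\|H\|+\epsilon$ satisfies $\operatorname{dist}(E,\sigma(H+W_i))\ge\gamma$ for some $i$. For this $i$, the Combes-Thomas estimate \cite{CT} for operators of finite range gives
\begin{equation}
\label{ct}
|\langle\delta_m,(H+W_i-E)^{-1}\delta_n\rangle|\le Ce^{-c|m-n|},
\end{equation}
with $C,c>0$ independent of $E$.

Let $\ell>2\rho$ be a multiple of the period of $V$, and put $L=2N\ell$. Let $W$ be the $L$-periodic potential that agrees with $W_i$ on $I_i=[2(i-1)\ell,2i\ell)$, for $i=1,\ldots,N$. Suppose that $E\in\sigma(H+W)$. Then $(H+W)u=Eu$ has a solution for which $|u|$ is $L$-periodic, with $\ell^2$ norm $1$ over a period. Choose $i$ as above. The vector $(H+W_i-E)\mathbf 1_{I_i}u$ is supported within distance $\rho$ of the endpoints of $I_i$, and its norm is bounded independently of $\ell$. So \eqref{ct} shows that $u(n)=O(e^{-c\ell})$ within distance $\rho$ of the midpoint $n_i$ of $I_i$. By periodicity, the same holds near $n_i+L$.

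It follows that the restriction of $u$ to $[n_i,n_i+L)$ is an approximate eigenvector of the compression $M_i$ of $H+W$ to this interval, and $\operatorname{dist}(E,\sigma(M_i))=O(e^{-c\ell})$. The matrices $M_1,\ldots,M_N$ have at most $NL$ eigenvalues altogether. Thus $|\sigma(H+W)|=O(\ell e^{-c\ell})$, and we take $\ell$ large.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lgap}]
Given a periodic $W$, pick a common period $p$ of $V$ and $W$, and let $z(W)$ be the number of zeros of
\[
D_W(\zeta)=\det\bigl((H+W)(\zeta)-E\bigr)
\]
on the unit circle, counted with multiplicity. This number does not depend on $p$. Indeed, the determinant for the period $Mp$, evaluated at $\zeta^M$, equals $\prod_{\omega^M=1}D_W(\omega\zeta)$.

Let $W_0$ minimize $z(W)$ among all periodic $W$, of all periods, with $\|W\|_\infty<\epsilon$. We must show that $z(W_0)=0$.

Fix any common period $p$ of $V$ and $W_0$. Choose $\delta\in(0,1)$ so small that all zeros of $D_{W_0}$ in the annulus $1-\delta\le|\zeta|\le1+\delta$ lie on the unit circle. If $W$ is $p$-periodic and close to $W_0$, then $D_W$ has exactly $z(W_0)$ zeros in this annulus, by Rouch\'e's theorem. By minimality, these all lie on the circle. So $W$ is a minimizer, too. Moreover, the real function $D_W$ has no zeros on $(1,1+\delta]$, and thus
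\begin{equation}
\label{sign}
D_W(1)\,D_{W_0}(1+\delta)\ge0
\end{equation}
for all $p$-periodic $W$ close to $W_0$.

Now assume that $z(W_0)>0$, so $E$ is an eigenvalue of $(H+W_0)(\zeta_0)$ for some $|\zeta_0|=1$. If $\zeta_1$ is a root of unity close to $\zeta_0$, then $(H+W_0)(\zeta_1)$ has an eigenvalue $E_1$ close to $E$. As we just saw, $W_0+E-E_1$ is again a minimizer. We rename it $W_0$, and we multiply $p$ by the order of $\zeta_1$. We then have that $D_{W_0}(1)=0$, and \eqref{sign} holds for this new choice of $W_0$ and $p$, with a new $\delta$.

The function $W\mapsto D_W(1)$ on $\R^p$ is affine in each variable, so it is harmonic. By \eqref{sign}, it has a local extremum at $W_0$, and hence it is constant. This is impossible, because it contains the monomial $W(0)\cdots W(p-1)$ with coefficient $1$.
\end{proof}

We turn to the second perturbation. Write $\mu_n(T)$ for the spectral measure of $T$ and $\delta_n$, and $\|\cdot\|_{TV}$ for the total variation norm. The main point of the following statement is that $a$ depends neither on $p$ nor on $\widetilde V$.

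\begin{Proposition}
\label{Psmooth}
Let $H=L_h+V\in\mathcal P$, $B\ge\|H\|$, $N\in\N$ and $\kappa,\epsilon\in(0,1)$. Then there are $a>0$ and $p_0$ with the following property. Suppose that $p\ge p_0$, that $\widetilde V$ is $p$-periodic and agrees with $V$ on $[-\kappa p,\kappa p]$, and that $\widetilde H=L_h+\widetilde V$ has norm at most $B$. Then
\[
H'=\widetilde H+\frac ap\,(S^p+S^{-p})
\]
satisfies $\|\mu_n(H')-\mu_n(H)\|_{TV}\le\epsilon$ for $|n|\le N$.
\end{Proposition}
\begin{proof}
Put $U=S^p$ and $t=a/p$. We will estimate $\langle\delta_n,(g(H')-g(H))\delta_n\rangle$ for $g\in C_0^\infty(\R)$ with $|g|\le1$. All error terms will be uniform in $g$, $\widetilde V$ and $|n|\le N$.

Fix a smooth $2\pi$-periodic function $0\le\chi\le1$ that vanishes near $0$ and $\pi$ and has mean value $\chi_0\ge1-\epsilon/4$. Choose $\delta\in(0,1)$ so that $|\sin\xi|\ge\delta$ on its support. Also, fix $\eta\in C_0^\infty(-2,2)$ with $\eta=1$ on $[-1,1]$. Constants $C$ will depend only on $\chi$, $\delta$ and $\eta$.

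The operators $\widetilde H$ and $U$ commute, so they have a joint functional calculus. We let $x$ and $e^{i\xi}$ be the corresponding variables and write $\chi(U)$ for the operator given by $\chi(\xi)$. The operator $H'$ corresponds to $x+2t\cos\xi$. The spectral measure of $U$ and $\delta_n$ is $d\xi/2\pi$, so
\begin{equation}
\label{e1}
|\langle\delta_n,(1-\chi(U))g(H')\delta_n\rangle|\le1-\chi_0\le\epsilon/4.
\end{equation}
For the remaining part, we use the uniformly convergent Fourier series
\[
\chi(\xi)g(x+2t\cos\xi)=\sum_{m\in\Z}g_m(x)e^{im\xi}.
\]
It gives
\begin{equation}
\label{e2}
\langle\delta_n,\chi(U)g(H')\delta_n\rangle=\sum_{m\in\Z}\langle\delta_n,g_m(\widetilde H)\delta_{n-mp}\rangle.
\end{equation}
Clearly $|g_m|\le1$. If we write $g(x)=\int\widehat g(s)e^{isx}\,ds$, then $\widehat g_m(s)=\widehat g(s)b_m(ts)$, with
\[
b_m(\tau)=\frac1{2\pi}\int_0^{2\pi}\chi(\xi)e^{i(2\tau\cos\xi-m\xi)}\,d\xi.
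\]
If $|\tau|\ge\max\{1,|m|/\delta\}$, then $|2\sin\xi+m/\tau|\ge\delta$ on the support of $\chi$. Four integrations by parts thus show that
\begin{equation}
\label{nonstat}
|b_m(\tau)|+|b_m'(\tau)|\le C|\tau|^{-4}
\end{equation}
for these $\tau$, uniformly in $m$.

We now separate high and low frequencies. Let $\Lambda\ge1$ and $\lambda_m=\max\{\Lambda,|m|/\delta\}$, and write $g_m=G_m+R_m$, where
\[
\widehat R_m(s)=\widehat g(s)r_m(ts),\qquad r_m(\tau)=b_m(\tau)\bigl(1-\eta(\tau/\lambda_m)\bigr).
\]
By \eqref{nonstat}, $\|r_m\|_{L^2}+\|r_m'\|_{L^2}\le C\lambda_m^{-3}$. Plancherel's theorem and the Cauchy-Schwarz inequality then show that $r_m(\tau)=\int k_m(y)e^{-i\tau y}\,dy$, with $\|k_m\|_{L^1}\le C\lambda_m^{-3}$. Since $R_m(x)=\int g(x-ty)k_m(y)\,dy$, we obtain that
\begin{equation}
\label{e3}
\sum_m\|R_m\|_\infty\le C\sum_m\lambda_m^{-3}\le C\Lambda^{-2}\le\epsilon/4,
\end{equation}
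provided $\Lambda$ is large enough. We fix such a $\Lambda$.

In particular, $|G_m|\le2$. Also, $\widehat G_m$ is supported by $|s|\le\sigma_m=2\lambda_m/t$. So $G_m$ is entire, and Bernstein's inequality gives $|G_m^{(j)}(0)|\le2\sigma_m^j$. With $\rho$ denoting the range of $h$, we now set
\[
a=\frac{8eB\rho\Lambda}{\delta\kappa},\qquad d_m=\frac{\kappa p}{2\rho}\max\{1,|m|\}.
\]
Since $\lambda_m\le(\Lambda/\delta)\max\{1,|m|\}$, these choices ensure that $eB\sigma_m\le d_m/2$. So on $[-B,B]$, the terms of degree $j>d_m$ in the Taylor series of $G_m$ contribute at most
\[
2\sum_{j>d_m}\frac{(B\sigma_m)^j}{j!}\le2\sum_{j>d_m}\Bigl(\frac{eB\sigma_m}j\Bigr)^j\le4\cdot2^{-d_m}.
\]
For $j\le d_m$, we use that $\widetilde H^j$ has range at most $j\rho$. If $m\ne0$, this gives $\langle\delta_n,\widetilde H^j\delta_{n-mp}\rangle=0$. If $m=0$ and $\kappa p\ge2N$, it gives $\langle\delta_n,\widetilde H^j\delta_n\rangle=\langle\delta_n,H^j\delta_n\rangle$, because only sites from $[-\kappa p,\kappa p]$ are involved. Since $\sum_m2^{-d_m}\to0$ as $p\to\infty$, we conclude that
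\begin{equation}
\label{e4}
\sum_m\langle\delta_n,G_m(\widetilde H)\delta_{n-mp}\rangle=\langle\delta_n,G_0(H)\delta_n\rangle+o(1).
\end{equation}

Finally, $G_0(x)=\int g(x-ty)k(y)\,dy$, where $k$ is the Schwartz function whose Fourier transform is $b_0(\tau)\eta(\tau/\Lambda)$. It does not depend on $p$, and $\int k=\chi_0$. The measure $\mu_n(H)$ has a density $f\in L^1$, translations are continuous in $L^1$, and $t\to0$. Therefore
\begin{align}
\label{e5}
\langle\delta_n,G_0(H)\delta_n\rangle&=\iint g(x)f(x+ty)k(y)\,dx\,dy\\
\nonumber
&=\chi_0\langle\delta_n,g(H)\delta_n\rangle+o(1).
\end{align}
Replacing $\chi_0$ by $1$ here costs at most $\epsilon/4$. By combining \eqref{e1}, \eqref{e2} and \eqref{e3}--\eqref{e5}, we thus see that
\[
|\langle\delta_n,(g(H')-g(H))\delta_n\rangle|\le3\epsilon/4+o(1).
\]
Now take the supremum over $g$.
\end{proof}

\section{Proof of Theorem \ref{Tsharp}}
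Let $\mathcal X$ be the Banach space of triples $X=(h,v,\alpha)$, with $h\in\ell^1(\Z)$ real and even, $v\in C(\T)$ real, and $\alpha\in\R$. We use the norm $\|h\|_{\ell^1}+\|v\|_\infty+|\alpha|$. Write $H(X,\theta)$ for the operator \eqref{qp}, now with rational $\alpha$ allowed. It is locally bounded and strongly continuous in $(X,\theta)$, so $\mu_n(H(X,\theta))$ is weakly continuous in $(X,\theta)$.

Put $\kappa_j=8^{-j}$. We will construct nested closed balls $\mathcal B_j\subset\mathcal X$, with centers $X_j=(h_j,v_j,\alpha_j)$ and radii $r_j\le2^{1-j}$. The frequency $\alpha_j=c_j/q_j$ will be a fraction in lowest terms, the operator $T_j=H(X_j,0)$ will be in $\mathcal P$, and $v_j$ will be constant on each of the arcs
\begin{equation}
\label{flat}
\Bigl\{\theta:\Bigl|\theta-\frac i{q_j}\Bigr|\le\frac{1-\kappa_j}{2q_j}\Bigr\},\qquad i=0,\ldots,q_j-1.
\end{equation}
We start with $h_1=\delta_1+\delta_{-1}$, $v_1=0$, $\alpha_1=0/1$ and $r_1=1$. Note that then $\|h\|_{\ell^1}+\|v\|_\infty\le3$ on $\mathcal B_1$.

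Suppose that $\mathcal B_j$ has been constructed, and abbreviate $\kappa=\kappa_j$ and $V(n)=v_j(n\alpha_j)$. Proposition \ref{Pthin} provides a periodic $W$ with
\[
\|W\|_\infty<r_j/4,\qquad|\sigma(T_j+W)|<\kappa.
\]
Fix a continuous function $0\le F_j\le1$ that equals $1$ on $\sigma(T_j+W)$ and for which $O_j=\{x:F_j(x)>0\}$ has measure less than $\kappa$. Let $a$ be the constant from Proposition \ref{Psmooth}, for $H=T_j$, $B=4$, $N=j$ and $\epsilon=\kappa$.

There are arbitrarily large $p\in\N$ for which $cq_j-c_jp=1$ has a solution $c\in\Z$. Take such a $p$, and put $q_{j+1}=p$ and $\alpha_{j+1}=c/p$. This fraction is in lowest terms, and $\alpha_{j+1}-\alpha_j=1/(pq_j)$. Since $v_j$ is constant on the arcs \eqref{flat}, it follows that
\begin{equation}
\label{agree}
v_j(n\alpha_{j+1})=V(n)\qquad\text{for }|n|\le(1-\kappa)p/2.
\end{equation}
Let $\widetilde V$ be the $p$-periodic potential that is given on $|n|\le p/2$ by
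\[
\widetilde V(n)=\begin{cases}
v_j(n\alpha_{j+1})+W(n)&\text{if }\kappa p<|n|<p/2,\\
v_j(n\alpha_{j+1})&\text{otherwise.}
\end{cases}
\]
As $n$ runs through $\Z/p\Z$, the point $n\alpha_{j+1}$ runs through the centers of the arcs \eqref{flat} of level $j+1$. We let $v_{j+1}$ equal $\widetilde V(n)$ on the arc centered at $n\alpha_{j+1}$, and we interpolate linearly between neighboring arcs. Finally, put
\[
h_{j+1}=h_j+\frac ap\,(\delta_p+\delta_{-p}).
\]
We then have that
\[
T_{j+1}=\widetilde H+\frac ap\,(S^p+S^{-p}),\qquad\widetilde H=L_{h_j}+\widetilde V.
\]

Call $n$ \textit{good} if $2\kappa p\le|n|\le(1-2\kappa)p/2$. I claim that the following statements hold if $p$ is sufficiently large.
\begin{enumerate}
\item[(i)] $p$ exceeds $j$ and the range of $h_j$, and $a/\varphi(p)\le\kappa$.
\item[(ii)] $\|X_{j+1}-X_j\|\le r_j/2$.
\item[(iii)] $\|\mu_n(T_{j+1})-\mu_n(T_j)\|_{TV}\le\kappa$ for $|n|\le j$.
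\item[(iv)] There are at least $(1-7\kappa)p$ good $n$, and each of these satisfies $\langle\delta_n,F_j(T_{j+1})\delta_n\rangle>1-\kappa$.
\end{enumerate}
Statement (i) is clear because $a$ does not depend on $p$. As for (ii), the changes in $h$ and $\alpha$ are $O(1/p)$, and
\[
\|v_{j+1}-v_j\|_\infty\le\|W\|_\infty+\max_{|\theta-\theta'|\le1/p}|v_j(\theta)-v_j(\theta')|.
\]
Statement (iii) is Proposition \ref{Psmooth}; note that $\|\widetilde H\|\le4$ and, by \eqref{agree}, $\widetilde V=V$ on $[-\kappa p,\kappa p]$.

The count in (iv) is immediate. If $n$ is good, then \eqref{agree} shows that $\widetilde V=V+W$ within distance $\kappa p/2$ of $n$. Also, $\|T_{j+1}-\widetilde H\|\le2a/p$. So for any fixed polynomial $Q$,
\[
\langle\delta_n,Q(T_{j+1})\delta_n\rangle-\langle\delta_n,Q(T_j+W)\delta_n\rangle\to0
\]
as $p\to\infty$, uniformly in good $n$. Both operators have norm at most $4$, so this extends to $Q=F_j$ by uniform approximation. Since $F_j(T_j+W)=1$, we obtain (iv).

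Fix a $p$ for which (i)--(iv) hold. Let $\Theta_j\subset\T$ be the union of those arcs of level $j+1$ that are centered at $n\alpha_{j+1}$ with $n$ good. This is a compact set, and
\[
|\Theta_j|\ge(1-7\kappa_j)(1-\kappa_{j+1})\ge1-8\kappa_j.
\]
If $\theta$ lies in the arc centered at $n\alpha_{j+1}$, then $H(X_{j+1},\theta)=T_{j+1}^{(n)}$. So (iv) says that
\begin{equation}
\label{typ}
\langle\delta_0,F_j(H(X,\theta))\delta_0\rangle>1-\kappa_j\qquad\text{for all }\theta\in\Theta_j
\end{equation}
when $X=X_{j+1}$. By continuity and compactness, we can choose $0<r_{j+1}\le r_j/2$ so small that \eqref{typ} holds for all $X\in\mathcal B_{j+1}$. Since $q_{j+1}>j$, we can also demand that no fraction with denominator at most $j$ lie within distance $r_{j+1}$ of $\alpha_{j+1}$. By (ii), $\mathcal B_{j+1}\subset\mathcal B_j$, and by (i), $T_{j+1}\in\mathcal P$. This completes the inductive step.

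Let $X=(h,v,\alpha)$ be the common point of the balls $\mathcal B_j$, and put $H_\theta=H(X,\theta)$. Our last requirement on the radii makes $\alpha$ irrational. By (i),
\[
\sum_{k\ge1}\frac{k|h(k)|}{\varphi(k)}\le1+\sum_{j\ge1}\kappa_j<\infty.
\]

To prove (1), fix $n\in\Z$. The measures $\mu_n(T_j)$ are absolutely continuous, and by (iii), they converge in total variation, so their limit is absolutely continuous. (This way of retaining absolute continuity along periodic approximations goes back to Avron-Simon \cite{AS}.) They also converge weakly to $\mu_n(H_0)$. Thus all $\mu_n(H_0)$ are absolutely continuous, and so is $H_0$.

To prove (2), let
\[
Z=\bigcap_{i\ge1}\bigcup_{j\ge i}O_j.
\]
This is a null set because $\sum|O_j|<\infty$. By the Borel-Cantelli lemma, almost every $\theta$ lies in $\Theta_j$ for all large $j$. For such a $\theta$, \eqref{typ} shows that $\mu_0(H_\theta)(O_j)>1-\kappa_j$ for all large $j$, and thus $\mu_0(H_\theta)(Z)=1$. Since $\mu_n(H_\theta)=\mu_0(H_{\theta+n\alpha})$, it follows that for almost every $\theta$, the set $Z$ carries $\mu_n(H_\theta)$ for all $n\in\Z$. It then carries every spectral measure of $H_\theta$. \hfill$\square$

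\end{document}
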